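# W\*-superrigidity for actions of mapping class groups and Out(Fₙ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free ergodic probability measure preserving action of a mapping class group of genus at least 3, or of $\mathrm{Out}(\mathbb F_n)$ with $n\ge3$, is W\*-superrigid. This settles a conjecture of Chifan, Ioana and Kida and answers a question of Guirardel and Horbez. The proof adapts Ding's method of splitting a central state along boundary projections in a bidual. We also prove that the group factors of these mapping class groups, and of cocompact lattices in $\mathrm{SL}_3(\mathbb R)$, have no Cartan subalgebra.

## 1. Introduction

Two actions are *virtually conjugate* if, after dividing by finite normal subgroups, they are induced from conjugate actions of finite index subgroups. A free ergodic probability measure preserving (pmp) action $\Gamma\curvearrowright X$ is *W\*-superrigid* if $L^\infty(X)\rtimes\Gamma$ determines it up to virtual conjugacy. A Cartan inclusion is of *group measure space type* if it is isomorphic to $L^\infty(Y)\subset L^\infty(Y)\rtimes\Lambda$ for a free ergodic pmp action.

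### Previous results

Orbit equivalence superrigidity was proved by Kida for mapping class groups [Ki08b] and by Guirardel and Horbez for $\mathrm{Out}(\mathbb F_n)$ [GH]. At the level of von Neumann algebras, the best results I know are the following.

- Chifan, Ioana and Kida [CIK15] used [PV14] to prove W\*-superrigidity of all actions for central quotients of braid groups and for mapping class groups in genus at most 2. They conjectured the same in every genus $g\ge3$. Surface braid groups were treated in [CK15].
- In arbitrary genus, Bernoulli actions are W\*-superrigid [HHI]. Proper proximality [BIP21, HHL] gives uniqueness of *weakly compact* Cartan subalgebras in crossed products, and their absence in group factors. The same is known for higher-rank lattices [BIP21].
- For $\mathrm{Out}(\mathbb F_n)$, Guirardel and Horbez ask to what extent an action is determined by its von Neumann algebra [GH, §1.1].

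### New results

Let $G$ be either the mapping class group of an orientable surface of genus $g$ with $p$ punctures, where $3g+p\ge6$, or $\mathrm{Out}(\mathbb F_n)$ with $n\ge3$.

**Theorem A.** *Let $\Gamma\le G$ contain a pseudo-Anosov (respectively, fully irreducible) element and two commuting nonamenable subgroups. Let $\Gamma\curvearrowright X$ be free, ergodic and pmp, and put $M=L^\infty(X)\rtimes\Gamma$. If $A\subset M$ is a Cartan subalgebra and some amplification $A^t\subset M^t$ is of group measure space type, then $A$ is unitarily conjugate to $L^\infty(X)$.*

**Corollary B.** *Let $\Gamma\le G$ have finite index. Let $\Gamma\curvearrowright X$ and $\Lambda\curvearrowright Y$ be free ergodic pmp actions, where $\Lambda$ is any countable group. If $(L^\infty(X)\rtimes\Gamma)^t\cong L^\infty(Y)\rtimes\Lambda$ for some $t>0$, then the actions are virtually conjugate.*

For group factors we can exclude all Cartan subalgebras, with no weak compactness or weak amenability assumption.

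**Theorem C.** *Let $\Gamma$ be a finitely generated, icc, properly proximal group with the rapid decay property and finite Assouad–Nagata dimension. Then $L\Gamma$ has no diffuse regular abelian subalgebra, and in particular no Cartan subalgebra.*

*This applies to mapping class groups of genus at least 3, and to cocompact lattices with trivial centre in $\mathrm{SL}_3(k)$ for $k=\mathbb R,\mathbb C,\mathbb Q_p$.*

To my knowledge, these are the first lattices in higher-rank simple groups whose factors are shown to have no Cartan subalgebra. I do not prove uniqueness among *all* Cartan subalgebras in Theorem A, and Theorem C does not cover $\mathrm{SL}_3(\mathbb Z)$.

### Method

The main idea comes from Ding [D, §§2–3], who builds on [DKP23] and on joint work with Kunnawalkam Elayavalli. In a bidual, boundary pieces become projections commuting with the right action, so a central state can be split. Exactness makes the part at infinity amenable. The part lying over a subgroup is cut into orthogonal pieces indexed by cosets and transferred to a basic construction.

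Ding uses relative biexactness for the first part and almost malnormality for the second. Stabilizers of curves and free factors are far from malnormal. We replace both hypotheses by a right-invariant geometric map on the Stone–Čech boundary. We then apply the splitting to the comultiplication of Popa and Vaes [PV10], in the spirit of [CP13, HPV13]. Theorem C combines the same bidual calculus with a new growth argument.

## 2. Boundary structures

Write $\partial\Gamma=\beta\Gamma\setminus\Gamma$, with its left and right $\Gamma$-actions. Suppose that $\Gamma$ acts on a countable connected graph $\mathcal X$ with base vertex $o$. Call $S\subset\Gamma$ *bounded* if $So$ is bounded. Let $I$ be the countable set of nonempty finite sets of vertices. The stabilizer $\Gamma_i$ of each $i\in I$ is bounded.

**Definition.** A *boundary structure* consists of such a graph, a standard Borel $\Gamma$-space $Z$, and a Borel map $b:\partial\Gamma\to Z\sqcup I$ with the following properties.

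- **(B1)** $b(g\omega h)=g\,b(\omega)$ for all $g,h\in\Gamma$.
- **(B2)** The action on $Z$ is amenable for every quasi-invariant probability measure $\nu$. In particular, there is an equivariant unital completely positive (ucp) map $\ell^\infty\Gamma\to L^\infty(Z,\nu)$.
- **(B3)** The closure of every bounded subset of $\Gamma$ is disjoint from $b^{-1}(Z)$.
- **(B4)** For each $i\in I$ there are $g_1,g_2,\ldots\in\Gamma$ such that $\Gamma_{g_ki}\cap\Gamma_{g_li}$ is finite whenever $k\ne l$.

**Proposition 2.1.** *Every subgroup $\Gamma\le G$ containing a pseudo-Anosov (respectively, fully irreducible) element is exact and has a boundary structure.*

*Proof.* Exactness of $G$ is proved in [Ki08a, Ha09, BGH], and it passes to subgroups.

Let $\mathcal X$ be the curve graph or the free factor graph. It is hyperbolic [MM99, BF14], and we let $Z$ be its Gromov boundary. Let $K$ be the boundary of Teichmüller space in Thurston's compactification, or the boundary of Outer space. Fix an interior point $x_0$. Let $K_a\subset K$ be the Borel set of minimal filling laminations, or of arational trees. We use three known facts.

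(a) There is a continuous equivariant surjection $\rho:K_a\to Z$ such that $g_kx_0\to x\in K_a$ implies $g_ko\to\rho(x)$ [Kl, BR15].

(b) The action $G\curvearrowright Z$ satisfies (B2). For mapping class groups this is in [Ki08a]. For $\mathrm{Out}(\mathbb F_n)$, the action on $K_a$ is Borel amenable [BGH]. The fibres of $\rho$ are finite-dimensional simplices, and taking vertices gives an equivariant Borel map from $Z$ to the nonempty finite subsets of $K_a$ [Gu00, BR15, GHL22]. Averaging the approximately equivariant maps $K_a\to\mathrm{Prob}(G)$ over these sets proves Borel amenability on $Z$.

(c) There is an equivariant Borel map $\Theta:K\setminus K_a\to I$, defined as follows.

- For a lamination $x$, the curves having zero intersection with $x$ fill a nonempty proper subsurface. Then $\Theta(x)$ is its set of essential boundary curves.
- For a tree $x$, take the conjugacy classes of the minimal nonelliptic proper free factors that act with dense orbits on their minimal subtrees. If there are none, take those of the proper free factors that arise as the smallest free factor containing a nontrivial point stabilizer. Finiteness, nonemptiness and measurability are proved in [Re, Ho16].

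For trees, $\Theta(x)$ depends only on the equivariant homeomorphism type of $x$.

For $\omega\in\partial G$ put $x_\omega=\lim_{g\to\omega}gx_0$. This lies in $K$ because the action on the interior is proper. Define $b(\omega)=\rho(x_\omega)$ if $x_\omega\in K_a$, and $b(\omega)=\Theta(x_\omega)$ otherwise. This map is Borel and left equivariant. To prove right invariance, fix $h\in G$.

For surfaces, the length functions of $gx_0$ and $ghx_0$ are comparable up to a multiplicative constant independent of $g$. Their projective limits therefore vanish on the same curves.

For $\mathrm{Out}(\mathbb F_n)$, fix an equivariant quasi-isometry $f$ between the trees $x_0$ and $hx_0$. After twisting the actions, $f$ is an equivariant quasi-isometry $gx_0\to ghx_0$ with the same constants. Let $y_g\in gx_0$ minimize the maximal displacement by a fixed basis, and call this minimum $t_g$. Then $t_g\to\infty$ as $g\to\infty$. Rescale both trees by $t_g^{-1}$, base them at $y_g$ and $f(y_g)$, and take ultralimits along $\omega$. The map $f$ induces an equivariant bi-Lipschitz homeomorphism between the limits. The limits have no global fixed point, and their minimal subtrees represent $x_\omega$ and $x_{\omega h}$. So these two trees are equivariantly bi-Lipschitz homeomorphic.

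In both cases, $x_\omega\in K_a$ if and only if $x_{\omega h}\in K_a$, and off $K_a$ we have $\Theta(x_\omega)=\Theta(x_{\omega h})$. On $K_a$, choose a sequence with $(g_kx_0,g_khx_0)\to(x_\omega,x_{\omega h})$. Since $d(g_ko,g_kho)$ is constant, (a) gives $\rho(x_\omega)=\rho(x_{\omega h})$. This proves (B1).

If $\omega\in\overline S$, then $g_kx_0\to x_\omega$ for some sequence in $S$, so (a) also gives (B3). Properties (B1)–(B3) pass to $\Gamma$.

Finally, a pseudo-Anosov or fully irreducible element $\gamma\in\Gamma$ is loxodromic and WPD on $\mathcal X$ [BFu02, BF14]. Thus, for each vertex $y$ and $r>0$, there is $k_0$ such that for every $k\ge k_0$ only finitely many elements move both $y$ and $\gamma^ky$ by at most $r$. Take $y\in i$, $r=\operatorname{diam}i$ and $g_k=\gamma^{kk_0}$ to obtain (B4). ∎

## 3. Splitting along the boundary

### Notation

Let $\mathcal M=C\rtimes\Gamma$ be a tracial crossed product with separable predual. The algebra $\ell^\infty\Gamma$ acts on $L^2\mathcal M$ by multiplying Fourier coefficients. Write $P_S$ for the projection given by $1_S$.

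We use Popa's intertwining theorem [Po06b]. For unital subalgebras $Q,D\subset\mathcal M$, the relation $Q\prec D$ holds if and only if $Q'\cap\langle\mathcal M,e_D\rangle$ contains a nonzero positive element of finite trace. If a group $\mathcal G$ of unitaries generates $Q$, then $Q\not\prec C$ if and only if some sequence $w_n\in\mathcal G$ satisfies $\|P_Fw_n\|_2\to0$ for every finite $F\subset\Gamma$.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. The representation of $\ell^\infty\Gamma=C(\beta\Gamma)$ on the Hilbert space ultrapower $(L^2\mathcal M)_{\mathcal U}$ extends to a normal representation $E$ of $C(\beta\Gamma)^{**}$. In particular, $E$ is defined on bounded Borel functions. It commutes with left and right multiplication by bounded sequences from $C$. Left and right multiplication by the $u_g$ implement the left and right translations.

For a unitary $w$ in the tracial ultrapower $\mathcal M^{\mathcal U}\subset(L^2\mathcal M)_{\mathcal U}$, define a probability measure on $\beta\Gamma$ by
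$$\mu_w(\Omega)=\langle E(1_\Omega)w,w\rangle .$$
Since $E(1_\Gamma)=\sup_{F\text{ finite}}P_F$, we have $\mu_w(\partial\Gamma)=0$ exactly when $w\in C^{\mathcal U}\rtimes\Gamma$.

In the rest of this section $\Gamma$ has a boundary structure. Write $\Omega_i$, $\Omega_I$ and $\Omega_Z$ for the preimages of $i$, $I$ and $Z$ under $b$. Thus
$$\beta\Gamma=\Gamma\sqcup\Omega_I\sqcup\Omega_Z .$$

Call a unitary $w\in\mathcal M^{\mathcal U}$ *adapted to* $Q\subset\mathcal M$ if $w^*Qw\subset C^{\mathcal U}\rtimes\Gamma$. This holds, for example, if $w$ commutes with $Q$. Define a ucp map $\Phi$ with values in $\mathbb B(L^2\mathcal M)$ by
$$\langle\Phi(f)\hat x,\hat y\rangle=\langle E(f)xw,yw\rangle\qquad(x,y\in\mathcal M).$$
It is left equivariant, and its range commutes with $C$.

**Lemma 3.1.** *If $w$ is adapted to $Q$ and $f$ is right invariant, then $\Phi(f)\in(JQJ)'=\langle\mathcal M,e_Q\rangle$.*

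*Proof.* For $\xi,\eta\in\mathcal M^{\mathcal U}$, the identity $\langle E(f)(\xi z),\eta\rangle=\langle E(f)\xi,\eta z^*\rangle$ holds when $z$ is in the algebraic crossed product of $C^{\mathcal U}$ by $\Gamma$. Both sides are $\|\cdot\|_2$-continuous in $z$, because $\xi$ and $\eta$ are bounded operators. So it holds for all $z\in C^{\mathcal U}\rtimes\Gamma$. Take $\xi=xw$, $\eta=yw$ and $z=w^*qw$ with $q\in Q$. ∎

### The part over the stabilizers

Let $e_i=P_{\Gamma_i}$ be the Jones projection of $C\rtimes\Gamma_i$. The canonical trace on $\langle\mathcal M,e_i\rangle$ is $\operatorname{Tr}(T)=\sum_{g\in\Gamma/\Gamma_i}\langle T\hat u_g,\hat u_g\rangle$. If $T\ge0$ has finite trace, $x\in\mathcal M$ and $p_F=1-P_{F\Gamma_i}$, then
$$\|p_FT\hat x\|^2=\operatorname{Tr}(e_ix^*Tp_FTxe_i)\le\|x\|^2\operatorname{Tr}(Tp_FT)\longrightarrow0\tag{1}$$
as the finite set $F$ increases to $\Gamma$.

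**Lemma 3.2.** *Let $w$ be adapted to $Q$.*

1. *If $\mu_w(\Omega_i)>0$, then $Q\prec C\rtimes\Gamma_i$.*
2. *If $\mu_w(\Omega_I)=1$, then for every $\varepsilon>0$ there is a finite union $S$ of cosets $g\Gamma_i$ ($g\in\Gamma$, $i\in I$) such that $\|q-P_Sq\|_2\le\varepsilon$ for all unitaries $q\in Q$.*

*Proof.* Put $T_i=J\Phi(1_{\Omega_i})J$. The set $\Omega_i$ is right invariant and left $\Gamma_i$-invariant. So $T_i\in Q'\cap\langle\mathcal M,e_i\rangle$ by Lemma 3.1. Moreover,
$$\operatorname{Tr}(T_i)=\sum_{g\in\Gamma/\Gamma_i}\mu_w(\Omega_{gi})\le1 .$$
This proves the first assertion.

For the second, we have $\sum_iT_i\hat1=\hat1$. Choose a finite $I_0$ with $\|\hat1-\sum_{i\in I_0}T_i\hat1\|\le\varepsilon/2$. Since the $T_i$ commute with $Q$, the same bound holds with $\hat q$ in place of $\hat1$. Now apply (1) to each $T_i$ with $i\in I_0$. ∎

The next lemma follows an idea of [HPV13].

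**Lemma 3.3.** *If $Q\subset\mathcal M$ is regular and $Q\prec C\rtimes\Gamma_i$ for some $i$, then $Q\prec C$.*

*Proof.* For $j\in I$, let $\mathcal H_j$ be the closed subspace of those $\xi\in L^2\mathcal M$ with
$$\inf_{F\text{ finite}}\ \sup_{q\in U(Q)}\|(1-P_{F\Gamma_j})q\xi\|=0 .$$
By Popa's theorem and (1), $\mathcal H_i\ne0$.

Let $v$ normalize $Q$ and let $\xi\in\mathcal H_j$. Then $U(Q)v\xi=vU(Q)\xi$. If $v_0$ is a finitely supported contraction and $x\in\mathcal M$, then
$$\|(v-v_0)q\xi\|\le\|v-v_0\|_2\|x\|+2\|\xi-\hat x\|\qquad(q\in U(Q)).$$
By Kaplansky's theorem this can be made uniformly small. Since $v_0P_{F\Gamma_j}q\xi$ is supported in $\operatorname{supp}(v_0)F\Gamma_j$, we get $v\xi\in\mathcal H_j$.

By regularity, $\mathcal H_j$ is a left $\mathcal M$-module. So $\mathcal H_j=L^2(\mathcal M)z_j$ for a projection $z_j\in\mathcal M$. Also $\mathcal H_{gj}=\mathcal H_ju_g^*$, whence $z_{gj}=u_gz_ju_g^*$.

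Suppose that $Q\not\prec C$. Choose $q_n\in U(Q)$ with $P_Fq_n\xi\to0$ for all finite $F$ and all $\xi$. If $\Gamma_j\cap\Gamma_k$ is finite, so is $F\Gamma_j\cap F\Gamma_k$. For $\xi\in\mathcal H_j$ and $\eta\in\mathcal H_k$, the number $\langle\xi,\eta\rangle=\langle q_n\xi,q_n\eta\rangle$ is approximated for large $F$, uniformly in $n$, by
$$\langle P_{F\Gamma_j\cap F\Gamma_k}q_n\xi,q_n\eta\rangle ,$$
which tends to $0$. Thus $z_jz_k=0$. Now (B4) gives infinitely many orthogonal projections of trace $\tau(z_i)>0$, a contradiction. ∎

### The amenable part

Say that $Q\subset C\rtimes\Gamma$ has *property* $(*)$ if there exist

- a von Neumann algebra $\mathcal N$ and a normal unital $*$-homomorphism $\pi:\mathcal M\to\mathcal N$;
- a ucp map $\psi:\ell^\infty\Gamma\to\pi(C)'\cap\mathcal N$, equivariant for $\operatorname{Ad}\pi(u_g)$;
- a $\pi(Q)$-central state on $\mathcal N$.

**Lemma 3.4.** *Property $(*)$ holds if $Q\prec C$. It also holds if $\mu_w(\Omega_Z)>0$ for some $w$ adapted to $Q$.*

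*Proof.* In the first case, take $\mathcal N=\langle\mathcal M,e_C\rangle\supset\ell^\infty\Gamma$ and the state $\operatorname{Tr}(T\,\cdot)/\operatorname{Tr}(T)$, where $T$ is given by Popa's theorem.

In the second case, $f\mapsto\Phi(1_{\Omega_Z}\cdot f\circ b)$ defines a nonzero equivariant positive operator valued measure on $Z$. By Lemma 3.1, its values lie in $C'\cap\langle\mathcal M,e_Q\rangle$. Composing with a faithful normal state on $\mathbb B(L^2\mathcal M)$ gives a quasi-invariant measure with the same null sets. So (B2) gives an equivariant completely positive map
$$\psi_0:\ell^\infty\Gamma\to C'\cap\langle\mathcal M,e_Q\rangle,\qquad k:=\psi_0(1)\ne0 .$$
The element $k$ commutes with $\mathcal M$. Choose $\delta>0$ with $r=1_{[\delta,1]}(k)\ne0$, and put
$$\mathcal N=r\langle\mathcal M,e_Q\rangle r,\qquad\pi(x)=xr,\qquad\psi=k^{-1/2}r\,\psi_0(\cdot)\,rk^{-1/2}.$$
The vector $r\hat1$ is nonzero and $Q$-central, so it defines a $\pi(Q)$-central state. ∎

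Call a crossed product $D\rtimes H$ *admissible* if $H$ is exact and $D$ contains an $H$-invariant, weakly dense, unital nuclear C\*-subalgebra $D_0$. The condition on $D$ is automatic if $D$ is abelian. The next argument is the bidual argument of [BC15] and [D, §2].

**Lemma 3.5.** *Let $N=D\rtimes H$ be admissible and let $\pi:N\to\mathcal N$ be a normal unital $*$-homomorphism. If there is an equivariant ucp map $\psi:\ell^\infty H\to\pi(D)'\cap\mathcal N$, then $\pi$ extends to a ucp map $\mathbb B(L^2N)\to\mathcal N$.*

*Proof.* By exactness, the full and reduced crossed products $\mathfrak B=(D_0\otimes\ell^\infty H)\rtimes H$ coincide and are nuclear [BO08, Theorems 4.3.4 and 5.1.7]. So $dfu_h\mapsto\pi(d)\psi(f)\pi(u_h)$ defines a ucp map on $\mathfrak B$. Let $\Psi:\mathfrak B^{**}\to\mathcal N$ be its normal extension.

The subalgebra $\mathfrak B_0=D_0\rtimes_rH$ is weakly dense in $N$. This gives a central projection $z\in\mathfrak B_0^{**}\subset\mathfrak B^{**}$ and a canonical isomorphism $\iota:N\to z\mathfrak B_0^{**}$. Normality of $\pi$ gives $\Psi\circ\iota=\pi$. Since $z\mathfrak B^{**}z$ is injective, $\iota$ extends to a ucp map $\mathbb B(L^2N)\to z\mathfrak B^{**}z$. Compose it with $\Psi$. ∎

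## 4. W\*-superrigidity

**Theorem 4.1.** *Let $\Gamma$ have a boundary structure and contain commuting nonamenable subgroups $H_1,H_2$. Let $M=B\rtimes\Gamma$ be an admissible tracial crossed product with separable predual. If $M=A\rtimes\Lambda$ is another tracial crossed product decomposition with $A$ abelian, then $A\prec B$.*

*Proof.* The algebra $M$ has a weakly dense exact C\*-subalgebra, so it is weakly exact. Hence $L\Lambda$ is weakly exact and $\Lambda$ is exact [BO08, §§14.1–14.2]. Thus $A\rtimes\Lambda$ is admissible too.

Let $(v_s)_{s\in\Lambda}$ be its canonical unitaries, and define the comultiplication
$$\Delta:M\to M\bar\otimes M,\qquad\Delta(av_s)=av_s\otimes v_s .$$
Regard $\mathcal M=M\bar\otimes M$ as $C\rtimes\Gamma$, where $C=M\bar\otimes B$.

**Step 1. If $H\le\Gamma$ is nonamenable, then $\Delta(LH)$ does not have $(*)$.**

Suppose that $\mathcal N,\pi,\psi$ and a state $\varphi$ witness $(*)$. Apply Lemma 3.5 to $B\rtimes\Gamma$ and the homomorphism $x\mapsto\pi(1\otimes x)$. We obtain a ucp extension
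$$\Xi:\mathbb B(L^2M)\to\pi(M\otimes1)'\cap\mathcal N ,$$
which is automatically $M$-bimodular.

Restrict $\Xi$ to $\ell^\infty\Lambda\subset\mathbb B(L^2(A\rtimes\Lambda))$. Its range commutes with $\pi(\Delta(A))=\pi(A\otimes1)$, and it is equivariant for $\operatorname{Ad}\pi(v_s\otimes v_s)$. By Lemma 3.5 applied to $A\rtimes\Lambda$, the homomorphism $\pi\circ\Delta$ extends to a ucp map on $\mathbb B(L^2M)$.

Composing with $\varphi$ gives an $LH$-central state on $\mathbb B(L^2M)$. Its restriction to $\ell^\infty\Gamma$ is an $H$-invariant mean, a contradiction.

**Step 2. Transfer to $\Lambda$.**

By Step 1 and Lemma 3.4, $\Delta(LH_j)\not\prec C$ for $j=1,2$. So there are $g_n\in H_1$ such that $w=(\Delta(u_{g_n}))$ satisfies $\mu_w(\Gamma)=0$. This unitary commutes with $\Delta(LH_2)$. By Step 1 and Lemma 3.4 again, $\mu_w(\Omega_Z)=0$. Hence $\mu_w(\Omega_I)=1$.

Lemma 3.2 now gives finite unions $S_k$ of cosets of stabilizers with
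$$\|(1-P_{S_k})\Delta(u_h)\|_2^2\le4^{-k}\qquad(h\in H_2,\ k\ge1).$$
Let $F_n$ be finite sets increasing to $\Gamma$. Choose $h_n\in H_2$ with $\|P_{F_n}\Delta(u_{h_n})\|_2^2\le1/n$. Writing $u_{h_n}=\sum_sa_sv_s$, we have
$$\|P_S\Delta(u_{h_n})\|_2^2=\sum_s\|a_s\|_2^2\,\|P_Sv_s\|_2^2\qquad(S\subset\Gamma).$$
The weights $\|a_s\|_2^2$ sum to $1$. Therefore some $s_n\in\Lambda$ satisfies
$$\sum_{k\ge1}2^k\|(1-P_{S_k})v_{s_n}\|_2^2+n\|P_{F_n}v_{s_n}\|_2^2\le2 .\tag{2}$$

**Step 3. Locating $A$.**

From now on we apply Section 3 to $M=B\rtimes\Gamma$. Put $v=(v_{s_n})\in M^{\mathcal U}$. By (2), $\mu_v(\Gamma)=0$.

Let $\mathcal D_0\subset M^{\mathcal U}$ consist of the elements represented by norm-bounded sequences whose Fourier supports lie in a single bounded subset of $\Gamma$. This is a $*$-algebra, and its weak closure $\mathcal D$ contains $M$. By (B3), $E(1_{\Omega_Z})$ vanishes on $\mathcal D_0$. By $\|\cdot\|_2$-density, it vanishes on $\mathcal D$.

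Each map $P_{g\Gamma_i}(x)=u_gE_{B\rtimes\Gamma_i}(u_g^*x)$ is contractive in operator norm. Since $1-P_{S_k}$ is a finite product of maps $1-P_{g\Gamma_i}$, the map $P_{S_k}$ is bounded in operator norm. As $S_k$ is bounded, $(P_{S_k}v_{s_n})_n\in\mathcal D_0$. By (2), $v\in\mathcal D$.

Suppose that $A\not\prec B\rtimes\Gamma_i$ for every $i$. For $a\in U(A)$, the unitary $v^*av$ lies in $A^{\mathcal U}$, so it commutes with $A$. By Lemma 3.2, its measure vanishes on $\Omega_I$. It also lies in $\mathcal D$, so its measure vanishes on $\Omega_Z$. Hence $v^*av\in B^{\mathcal U}\rtimes\Gamma$.

This shows that $v$ is adapted to $A$. So Lemma 3.2 gives $\mu_v(\Omega_I)=0$. But we also have $\mu_v(\Gamma)=\mu_v(\Omega_Z)=0$, which is impossible.

Thus $A\prec B\rtimes\Gamma_i$ for some $i$, and Lemma 3.3 gives $A\prec B$. ∎

*Proof of Theorem A.* Let $D\subset R$ be the Cartan inclusion of a free ergodic pmp action of $\mathbb Z$. The inclusion $A^t\bar\otimes D\subset M^t\bar\otimes R$ is of group measure space type. It is isomorphic to
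$$A\bar\otimes D^t\subset M\bar\otimes R^t=(L^\infty(X)\bar\otimes R^t)\rtimes\Gamma .$$
This crossed product is admissible, since $\Gamma$ is exact and acts trivially on $R^t$, which has a weakly dense UHF subalgebra. Proposition 2.1 and Theorem 4.1 give $A\bar\otimes D^t\prec L^\infty(X)\bar\otimes R^t$.

By the sequence criterion, $A\prec L^\infty(X)$. Cartan subalgebras of a II₁ factor related in this way are unitarily conjugate [Po06a, Theorem A.1]. ∎

*Proof of Corollary B.* When $3g+p\ge6$, the surface contains two disjoint subsurfaces, each a one-holed torus or a four-holed sphere. Each supports a nonabelian free group generated by powers of Dehn twists.

In $\mathrm{Out}(\mathbb F_n)$, consider the automorphisms $x_3\mapsto wx_3$ and $x_3\mapsto x_3w$, with $w\in\langle x_1,x_2\rangle$, that fix the other basis elements. They form two commuting nonabelian free groups.

So every finite index subgroup of $G$ satisfies the hypotheses of Theorem A, and the two actions are stably orbit equivalent. For mapping class groups, this implies virtual conjugacy [Ki08b]. For $\mathrm{Out}(\mathbb F_n)$, Guirardel and Horbez prove that every self-coupling of a suitable finite index subgroup maps equivariantly to $\mathrm{Out}(\mathbb F_n)$ [GH]. This gives virtual conjugacy by Furman's standard argument, as in [Ki08b]. ∎

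As a by-product we obtain primeness, which [CKP16] established for mapping class group factors in genus at most 2.

**Corollary 4.2.** *Let $\Gamma$ be as in Proposition 2.1. Every separable nonamenable II₁ factor $M=B\rtimes\Gamma$ with $B$ abelian is prime. This includes $B=\mathbb C$.*

*Proof.* Suppose that $M=P\bar\otimes Q$ with $P,Q$ of type II₁ and $Q$ nonamenable. Neither factor intertwines into the abelian algebra $B$. Choose a unitary $w\in P^{\mathcal U}$ with $\mu_w(\Gamma)=0$. If $\mu_w(\Omega_Z)>0$, Lemmas 3.4 and 3.5 give a $Q$-central state on $\mathbb B(L^2M)$, so $Q$ is amenable. Otherwise, Lemmas 3.2 and 3.3 give $Q\prec B$. Both are contradictions. ∎

## 5. Absence of Cartan subalgebras

Let $\Gamma$ be as in Theorem C. Fix a finite generating set $S$ and use the right-invariant word metric. Put $M=L\Gamma$ and $\mathfrak A=C_r^*\Gamma$. We use the hypotheses in the following forms.

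- **(RD)** There is a polynomial $P$ such that $\|x\|\le P(r)\|x\|_2$ whenever $x\in\mathbb C\Gamma$ is supported in a ball of radius $r$.
- **(AN)** There are $c_0,\ell$ such that, for every $r\ge1$, the group has a cover by sets of diameter at most $c_0r$ with each $r$-ball meeting at most $\ell$ of them.
- **(PP)** The right-invariant part of $C(\partial\Gamma)^{**}$ has no left-invariant state [BIP21, Theorem 4.3].

By (PP), there is no conjugation-invariant probability measure on $\partial\Gamma$. Since $\Gamma$ is icc, this gives:

- **(NI)** Every conjugation-invariant vector in $(\ell^2\Gamma)_{\mathcal U}$ is a multiple of $\hat1$.

Suppose that $A\subset M$ is diffuse and abelian, and that its normalizer $\mathcal G$ generates $M$. Put $N=M\bar\otimes A$, and write $x$ for $x\otimes1$.

A *model* is a contraction $V$ from $L^2M$ to a normal $N$-module such that $V(\xi a)=(1\otimes a)V\xi$ for all $a\in A$. Its *defect*, *mass* and *density* $h_V\in L^1(N)_+$ are given by
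$$d(V)=\max_{s\in S}\|u_sV-Vu_s\|,\qquad m(V)=\|V\hat1\|^2,\qquad\tau(h_Vy)=\langle yV\hat1,V\hat1\rangle .$$
If $d(V_n)\to0$, then $\|xV_n-V_nx\|\to0$ for every $x\in\mathfrak A$. Define
$$L(\varepsilon)=\inf\{\|h_V\|_\infty:\ d(V)\le\varepsilon,\ m(V)\ge\tfrac12\}.$$
We show that $L$ grows at most polynomially in $1/\varepsilon$, and also faster than any polynomial.

**Lemma 5.1.** *There are $K,D>0$ such that $L(\varepsilon)\le K\varepsilon^{-D}$ for $0<\varepsilon\le1$.*

*Proof.* Take the cover $(O_k)$ from (AN). Put $f_k(g)=\max(0,1-d(g,O_k)/r)$ and $\chi_k=f_k/(\sum_jf_j^2)^{1/2}$. Then
$$\sum_k|\chi_k(sg)-\chi_k(g)|^2\le8\ell/r^2\qquad(s\in S).$$
So the ucp map $\Psi_0(x)=\sum_k\chi_kx\chi_k$ satisfies $\|\Psi_0(u_s)-u_s\|\le4\ell/r^2$. With $\lambda=P((c_0+2)r)^2$, property (RD) gives
$$\langle\Psi_0(x^*x)\eta,\eta\rangle=\sum_k\|x\chi_k\eta\|^2\le\lambda\|x\|_2^2\|\eta\|^2\qquad(x\in M).$$
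Compose $\Psi_0$ with a conditional expectation $\mathbb B(L^2M)\to(JAJ)'$, which exists since $A$ is abelian. The resulting map $\Psi$ satisfies the same two estimates.

Let $R_a$ denote right multiplication by $a$. Let $V$ be the minimal Stinespring isometry of the ucp map $x\otimes a\mapsto\Psi(x)R_a$ on $M\otimes_{\min}A$. Positive elements of $M\otimes_{\min}A$ are norm limits of sums $\sum_jx_j\otimes p_j$ with $x_j\ge0$ and $p_j$ projections. Hence the vector functional of $V\eta$ is dominated by the normal functional
$$x\otimes a\mapsto\lambda\tau(x)\langle\eta a,\eta\rangle .$$
So the representation extends normally to $N$, and $V$ is a model with $m(V)=1$, $h_V\le\lambda$ and $d(V)^2\le8\ell/r^2$. Take $r=\sqrt{8\ell}/\varepsilon$. ∎

**Lemma 5.2.** *$L(\varepsilon)\to\infty$ as $\varepsilon\to0$.*

*Proof.* Otherwise there are models $V_n$ with $d(V_n)\to0$, $m(V_n)\ge\frac12$ and uniformly bounded densities. Let $h\in N_+$ be a weak\* limit point of the densities. For $x\in\mathfrak A$ and $a\in A$,
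$$\|(x\otimes1-1\otimes a)h^{1/2}\|_2\le\limsup_n\|xV_n\hat1-V_n\hat a\|\le\|x-a\|_2 .$$
Thus $(a\otimes1)h^{1/2}=(1\otimes a)h^{1/2}$. So $h^{1/2}$ is fixed by $\sum_jp_j\otimes p_j$ for every finite partition $(p_j)$ of $1$ in $A$. This gives $\frac12\le\tau(h)\le\|h\|\sum_j\tau(p_j)^2$, contradicting diffuseness. ∎

**Lemma 5.3.** *$L(3\varepsilon)/L(\varepsilon)\to0$ as $\varepsilon\to0$.*

*Proof.* Otherwise there are $\theta>0$ and $\varepsilon_n\to0$ with $L(3\varepsilon_n)>\theta\lambda_n$, where $\lambda_n=2L(\varepsilon_n)\to\infty$. Choose models $V_n$ with
$$d(V_n)\le\varepsilon_n,\qquad m(V_n)\ge\tfrac12,\qquad h_n:=h_{V_n}\le\lambda_n .$$
We will average these models, increase their mass, and then truncate their densities.

**Step 1. Averaging models.** For $v\in\mathcal G$, put $V^v\xi=V(\xi v)$, and let $x\otimes a$ act on the target as $x\otimes v^*av$. This is a model with the same defect as $V$. If $v_0\in\mathfrak A$ is unitary, then $\limsup_n\|V_n\hat v-v_0V_n\hat1\|\le\|v-v_0\|_2$. Therefore
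$$\limsup_n\|h_{V_n^v}-(v_0\otimes v)h_n(v_0\otimes v)^*\|_1\le2\|v-v_0\|_2 .\tag{3}$$
By Kaplansky's theorem, the right side can be made arbitrarily small.

For a finitely supported probability measure $\alpha$ on $\mathcal G$, put $V^\alpha\xi=\bigoplus_v\alpha(v)^{1/2}V^v\xi$. This model has defect at most $d(V)$ and density $\sum_v\alpha(v)h_{V^v}$.

Every representation of $\mathfrak A$ has a *normal part*, the largest subrepresentation that extends normally to $M$. It is invariant under the commutant. It contains every vector $\xi$ with $\|x\xi\|\le\|x\|_2$ for all $x\in\mathfrak A$. We denote the extended action by a dot. On an ultrapower it may differ from the coordinatewise action of $M$.

**Step 2. The densities.** Use the representation $E$ of Section 3 on $(L^2N)_{\mathcal U}$, viewing $N$ as $A\rtimes\Gamma$ for the trivial action. Let $\mathcal K_1$ be the part of the range of $E(1_{\partial\Gamma})$ that is normal for both the left and right actions of $\mathfrak A$. The unitaries $U_v=\mathrm{id}\otimes\operatorname{Ad}v$ commute with these actions and with $E$. So
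$$\kappa_1(v)\eta=v\cdot U_v\eta\cdot v^*$$
defines a unitary representation of $\mathcal G$ on $\mathcal K_1$.

The vector $\zeta=(h_n/\sqrt{\lambda_n})$ lies in $\mathcal K_1$. Indeed, $h_n^2/\lambda_n\le h_n$ gives $\|x\zeta\|,\|\zeta x\|\le\|x\|_2$ for $x\in\mathfrak A$. Also $|\tau(h_n(u_g^*\otimes a))|\le\|V_n\hat a\|\le\|a\|_2$. So each Fourier coefficient of $h_n$ has $L^2$-norm at most $1$, and $E(1_\Gamma)\zeta=0$.

We claim that $\kappa_1$ has no invariant unit vector $\eta$. Suppose it does. Let $\mathcal B\subset\mathbb B(\mathcal K_1)$ be the commutant of the right $M$-action and all the $U_v$. It contains the left $M$-action. Since $v\cdot\eta=U_v^*\eta\cdot v$, the vector state of $\eta$ on $\mathcal B$ is $\mathcal G$-central. By normality it is $M$-central.

For right-invariant $f\in C(\partial\Gamma)^{**}$, the compression of $E(f)$ to $\mathcal K_1$ lies in $\mathcal B$. So $f\mapsto\langle E(f)\eta,\eta\rangle$ is a left-invariant state, contradicting (PP).

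**Step 3. The operators $V_n^*V_n$.** Let $\mathcal K_2\subset(L^2M)_{\mathcal U}$ be the normal part for the left action of $\mathfrak A$. Put $\kappa_2(v)\eta=(v\cdot\eta)v^*$, where right multiplication is coordinatewise.

The contractions $T_n=V_n^*V_n$ asymptotically commute in norm with $\mathfrak A$. So $t=(T_n\hat1)$ lies in $\mathcal K_2$, and $x\cdot t=(T_n\hat x)$ for all $x\in M$. Consequently,
$$\kappa_2(v)t=\big((V_n^v)^*V_n^v\hat1\big).$$

We claim that the invariant vectors of $\kappa_2$ are the multiples of $\hat1$. Let $\eta=(\eta_n)$ be invariant, so that $y\cdot\eta=\eta y$ for all $y\in\operatorname{span}\mathcal G$. Given $g\in\Gamma$ and $\delta>0$, strong\* density gives such a $y$ with
$$\|u_g\eta-\eta y\|<\delta,\qquad\|u_g^*\eta-\eta y^*\|<\delta .$$
Along $\mathcal U$, both $u_g\eta_n\eta_n^*$ and $\eta_n\eta_n^*u_g$ are then within $\delta\|\eta\|$ of $\eta_ny\eta_n^*$ in $L^1$. So $\lim_{\mathcal U}\|[u_g,\eta_n\eta_n^*]\|_1=0$.

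By the Powers–Størmer inequality and (NI), $(\eta_n\eta_n^*)^{1/2}$ converges in $L^2$ along $\mathcal U$ to a scalar. By polar decomposition, $\eta\in M^{\mathcal U}$. On such vectors the extended and coordinatewise actions agree. Thus $\eta$ commutes with $\mathcal G$, hence with $M$, and (NI) proves the claim.

**Step 4. The improved model.** Put $c=\lim_{\mathcal U}m(V_n)\in[\frac12,1]$. The closed convex hull of an orbit of a unitary representation contains the projection of the vector onto the invariant subspace. For $\kappa_1\oplus\kappa_2$ and the vector $(\zeta,t)$, this projection is $(0,c\hat1)$.

Fix $\delta>0$. Choose $\alpha$ so that the $\alpha$-average of $(\zeta,t)$ is at distance less than $\delta$ from $(0,c\hat1)$. Then choose unitaries $v_0\in\mathfrak A$ sufficiently close to the finitely many $v\in\operatorname{supp}\alpha$. By (3), for some $n$, the model $W=V_n^\alpha$ and the element $k=\sum_v\alpha(v)(v_0\otimes v)h_n(v_0\otimes v)^*$ satisfy
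$$\|k\|_2\le\delta\sqrt{\lambda_n},\qquad\|h_W-k\|_1\le\delta,\qquad\|W^*W\hat1-c\hat1\|\le\delta .$$

Put $W'=\frac12(3W-WW^*W)$. The function $s(3-s^2)/2$ maps $[0,1]$ into itself, so $W'$ is a model. Its defect is at most $3\varepsilon_n$. With $\gamma=(3-c)/2\le5/4$, we have $\|W'\hat1-\gamma W\hat1\|\le\delta/2$. Hence
$$\|h_{W'}-\gamma^2k\|_1\le3\delta,\qquad m(W')\ge\gamma^2c-3\delta\ge\tfrac{25}{32}-3\delta .$$

By the Radon–Nikodym theorem for commutants, there is a contraction $q$ commuting with $N$ such that the model $qW'$ has density $\min(h_{W'},\theta\lambda_n)$. Its defect is still at most $3\varepsilon_n$.

The spectral projection $e=1_{(\theta\lambda_n,\infty)}(h_{W'})$ has trace at most $1/(\theta\lambda_n)$. So the mass lost in passing to $qW'$ is at most
$$\tau(eh_{W'})\le3\delta+\gamma^2\|k\|_2\|e\|_2\le3\delta+2\delta/\sqrt\theta .$$
For small $\delta$ we get $m(qW')\ge\frac12$. Thus $L(3\varepsilon_n)\le\theta\lambda_n$, a contradiction. ∎

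*Proof of Theorem C.* By Lemma 5.3, $L(\varepsilon/3)\ge3^{D+1}L(\varepsilon)$ for all small $\varepsilon$. Since $L\ge\frac12$, iterating contradicts Lemma 5.1.

The listed examples are finitely generated and icc. They are properly proximal by [BIP21, HHL]. They have rapid decay by [BM11, La00, RRS98], and finite Assouad–Nagata dimension by [Hu17, LS05]. ∎
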